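\documentclass{amsart}
\usepackage{amsthm,amsfonts,amsmath,amssymb}
\newcommand{\oC}{{\mathbb{C}}}
\newcommand{\oP}{{\mathbb{P}}}
\newcommand{\oQ}{{\mathbb{Q}}}
\newcommand{\oZ}{{\mathbb{Z}}}
\newcommand{\fg}{{\mathfrak{g}}}
\newcommand{\fsp}{{\mathfrak{sp}}}
\newcommand{\sA}{{\mathcal{A}}}
\newcommand{\sG}{{\mathcal{G}}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\Sp}{\operatorname{Sp}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title[Transverse Hilbert schemes and monodromy]{Transverse Hilbert schemes and the monodromy of Lagrangian fibrations}
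\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} We prove that a non-isotrivial Lagrangian fibration of a projective hyperk\"ahler manifold of dimension $2n\geq 4$ either has Zariski dense monodromy in $\Sp(2n)$ or is bi-Hamiltonian. For $n\geq 3$ the bi-Hamiltonian ones are, up to birational equivalence, exactly the transverse Hilbert schemes of elliptic K3 surfaces.
\end{abstract}

\maketitle

\thispagestyle{empty}

\section{Introduction}

A holomorphic map $f$ from a complex symplectic surface $Y$ to a curve $C$ gives rise to a sequence of integrable systems, introduced by Atiyah and Hitchin \cite[Ch.~6]{AH}. The $n$-th of them is the {\em transverse Hilbert scheme} $Y^{[n]}_f$ of those subschemes of length $n$ which $f$ embeds in $C$, together with its map $f^{[n]}$ to $S^nC$. Bielawski \cite{Bi} took up the problem of recognising the symplectic and hyperk\"ahler manifolds obtained in this way. He showed that a symplectic manifold with a second, compatible, Poisson structure is locally a transverse Hilbert scheme, provided that the Pfaffian polynomial of the recursion operator defines a submersion and that certain foliations are simple (see also \cite{GZ,Nicc}). The conclusion is local, and both the second Poisson structure and the leaf spaces are part of the hypothesis.
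\par
Our aim is a global answer for projective hyperk\"ahler manifolds, in which neither has to be assumed. If $f:Y\to\oP^1$ is an elliptic K3 surface, then $f^{[n]}$ extends to a Lagrangian fibration of $Y^{[n]}$ whose general fibre is a product of elliptic curves. It turns out that there is essentially no other way for the fibres of a non-isotrivial Lagrangian fibration to be special. Let $\pi:X\to B$ be a Lagrangian fibration of a projective hyperk\"ahler manifold of dimension $2n\geq 6$. We prove (Theorem \ref{main}) that exactly one of the following holds:
\begin{itemize}
\item[(a)] $\pi$ is isotrivial;
\item[(b)] the monodromy group of $\pi$ is Zariski dense in $\Sp(2n)$;
\item[(c)] $\pi$ is birational to $f^{[n]}$ for a non-isotrivial elliptic K3 surface $f:Y\to\oP^1$.
\end{itemize}
A non-isotrivial fibration is bi-Hamiltonian precisely in case (c). Nothing is assumed about the deformation type of $X$, the base, the singular fibres, or the existence of sections. In particular, if $\pi$ is not isotrivial, then one extra endomorphism of a very general fibre forces $X$ to be birational to the Hilbert scheme of a K3 surface. For $n=2$ the same is true with $Y^{[2]}$ replaced by a finite quotient of $Y\times Y$, and this change is necessary. We do not list the finite groups which occur for $n=2$, and we do not classify isotrivial fibrations, for which see \cite{KLM}.
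\par
It was known that the monodromy fixes only one line in the second cohomology of a fibre \cite{Voi,Og}, and hence acts irreducibly on the first rational cohomology. Van Geemen and Voisin \cite{vGV}, under a genericity assumption, and Bakker \cite{Bak}, in general, proved Matsushita's conjecture that the fibres of a non-isotrivial fibration vary maximally. These properties are shared by cases (b) and (c). Fourfolds fibred by Jacobians or by products of elliptic curves were studied by Markushevich \cite{Mark} and Kamenova \cite{Kam}, under assumptions on the degenerate fibres.
\par
We first show that the cubic of Donagi and Markman \cite{DM} forces the connected algebraic monodromy group of {\em any} algebraically completely integrable system to be a product of full symplectic groups (Theorem \ref{blocks}). On a hyperk\"ahler manifold the local monodromies are so small that there is either at most one factor, or $n$ factors of rank one. In the last section we treat the latter case. The covering of $X$ on which the factors can be told apart is branched, but its branch divisor can be contracted, and the singular Beauville--Bogomolov theorem then splits the covering into K3 surfaces. These take the place of the leaf spaces in \cite{Bi}.

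\section{Monodromy and bi-Hamiltonian systems}

\subsection{Integrable systems\label{systems}}

By an {\em integrable system} we mean a smooth projective morphism $\pi:X\to U$ of smooth connected complex algebraic varieties, whose fibres $X_b$ are connected and Lagrangian for an algebraic symplectic form $\sigma$ on $X$. The fibres are abelian varieties of dimension $n=\dim U$, with no preferred origin. Put $V=H^1(X_b,\oC)$. We identify these spaces for different $b$ by parallel transport for the Gauss--Manin connection $\nabla$. A relatively ample class gives $V$ a symplectic form $\langle\,,\rangle$. Let $\Gamma\subset \Sp(V)$ be the monodromy group, and $\fg$ the Lie algebra of its Zariski closure.
\par
We use two results of Deligne \cite[\S4]{Del}. The Lie algebra $\fg$ is semisimple. On any finite \'etale covering of $U$, the Hodge components of a flat tensor are flat (the theorem of the fixed part). The system is {\em isotrivial} if the Hodge structure on $V$ is locally constant. This happens if and only if $\Gamma$ is finite.
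\par
A holomorphic $2$-form $\tau$ on $X$ which vanishes on the fibres defines maps
$$\theta_\tau:T_bU\to H^{1,0}(X_b),\qquad v\mapsto (i_{\tilde v}\tau)_{|X_b},$$
where $\tilde v$ is any local lift of $v$. The map $\theta=\theta_\sigma$ is an isomorphism. For $v\in T_bU$ let $\kappa_v\in \End V$ be the derivative of the period map. It vanishes on $H^{0,1}$ and sends $y\in H^{1,0}$ to $(\nabla_v y)^{0,1}$. The symmetry in the next statement is the cubic condition of \cite{DM}.

\begin{proposition} The map $\phi(x)=\kappa_{\theta^{-1}(x^{1,0})}$, $x\in V$, takes values in $\fg$ and satisfies $\phi(x)y=\phi(y)x$ for all $x,y\in V$.\label{cubic}
\end{proposition}
\begin{proof} If $\gamma$ is a locally constant $1$-cycle in the fibres, then $\int_\gamma\theta$ is, up to sign, the fibre integral of $\sigma$, and so it is a closed $1$-form. Hence $\nabla_v\theta(w)=\nabla_w\theta(v)$ for coordinate vector fields $v,w$. Taking $(0,1)$-components gives the symmetry.
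\par
A $\fg$-invariant tensor extends to a flat section over a finite covering of $U$, and its Hodge components are flat. On a section of type $(p,q)$ the endomorphism $\kappa_v$ acts as the $(p-1,q+1)$-component of $\nabla_v$. Therefore $\kappa_v$ annihilates all $\fg$-invariant tensors. Since $\fg$ is semisimple, this implies $\kappa_v\in\fg$.
\end{proof}

\subsection{The algebraic monodromy group}

We need the following consequence of the classification of irreducible linear Lie algebras with nonzero first prolongation, due to Cartan and to Kobayashi and Nagano \cite{KN}. {\em Let $\mathfrak h\subset\mathfrak{gl}(W)$ be a complex semisimple Lie algebra acting irreducibly. If there is a nonzero linear map $\phi:W\to\mathfrak h$ with $\phi(x)y=\phi(y)x$, then $\mathfrak h$ is $\mathfrak{sl}(W)$ or $\fsp(W)$.} (All other algebras in that classification contain the scalars.)

\begin{theorem} For every integrable system there is an orthogonal decomposition $V=V_0\oplus V_1\oplus\dots\oplus V_m$ into symplectic subspaces such that
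$$\fg=\fsp(V_1)\oplus\dots\oplus\fsp(V_m).$$
The group $\Gamma$ permutes $V_1,\dots,V_m$ and acts on $V_0$ through a finite group. The projections onto the $V_i$ have Hodge type $(0,0)$.\label{blocks}
\end{theorem}
\begin{proof} Call a nonzero symplectic subspace $W\subset V$ a {\em block} if $\fsp(W)$, acting by zero on $W^\perp$, is an ideal of $\fg$. If $W\neq W'$ are blocks, then $\fsp(W')$ commutes with $\fsp(W)$. It therefore acts on $W$ by scalars, hence by zero, and $W\perp W'$. Let $V_1,\dots,V_m$ be all the blocks and $V_0$ the orthogonal complement of their sum. Both $\Gamma$ and $\Aut(\oC)$ permute the blocks, so $V_0$ is $\Gamma$-invariant and defined over $\oQ$.
\par
By the theorem of the fixed part, the semisimple algebra $\End_\fg V$ is a Hodge substructure of $\End V$, and so is its centre. Endomorphisms of type $(1,-1)$ or $(-1,1)$ are nilpotent, so the centre has type $(0,0)$. The projections onto the $V_i$ are central. In particular, $V_0$ is a rational variation of Hodge structure.
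\par
Fix $b$ and write $V=\bigoplus W_j$ as a sum of irreducible $\fg$-modules. For $x\in W_i$ and $y\in W_j$ with $i\neq j$ we have $\phi(x)y=\phi(y)x\in W_i\cap W_j=0$. Thus $\phi(W_i)$ lies in the ideal $\fg_i$ of elements of $\fg$ which vanish on all $W_j$, $j\neq i$. Suppose that $\phi(W_i)\neq 0$. Then $\fg_iV=W_i$, and the $\fg_i$-invariants in $V$ are $\bigoplus_{j\neq i}W_j$. These invariants are also $(\fg_iV)^\perp$, so $W_i$ is symplectic. By the result quoted above, the image of $\fg$ in $\mathfrak{gl}(W_i)$ is $\fsp(W_i)$. This algebra is simple, so $\fg_i=\fsp(W_i)$ and $W_i$ is a block.
\par
It follows that every $\kappa_v$ vanishes on $V_0$. The Hodge structure on $V_0$ is then locally constant, and $\Gamma$ preserves both a lattice and a definite Hermitian form on $V_0$. Hence $\fg$ acts trivially on $V_0$, which proves the theorem.
\end{proof}

We keep the name {\em blocks} for $V_1,\dots,V_m$. Each of them meets $H^{1,0}$ in a Lagrangian subspace.

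\subsection{Bi-Poisson structures}

Let $\Pi$ be a Poisson bivector compatible with $\sigma^{-1}$. The characteristic polynomial of the recursion operator $R=\Pi\circ\sigma$ is the square of a polynomial of degree $n$, called the {\em Pfaffian polynomial} in \cite{Bi}.

\begin{definition} An integrable system is {\em bi-Hamiltonian} if there is a rational Poisson bivector on $X$, compatible with $\sigma^{-1}$, such that the coefficients of its monic Pfaffian polynomial are pullbacks of $n$ algebraically independent rational functions on $U$.
\end{definition}

\begin{proposition} All blocks of a bi-Hamiltonian system have dimension $2$.\label{biham}
\end{proposition}
\begin{proof} The roots $w_1,\dots,w_n$ of the Pfaffian polynomial are coordinates near a general point of $U$. Near a general point of $X$ there are functions $u_a$ such that $\sigma=\sum\sigma_a$, where $\sigma_a=dw_a\wedge du_a$ is the component of $\sigma$ on the $w_a$-eigenspace of $R$ (see \cite{Fer} and \cite[\S2]{Bi}). Thus the $\sigma_a$ are closed meromorphic $2$-forms on the preimage of a small open subset of $U$.
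\par
Put $\alpha_a=\theta(\partial/\partial w_a)$. Every class in $H_1(X_b)$ is represented by a cycle $\gamma$ avoiding the poles. The fibre integral of $\sigma_a$ over $\gamma$ is $\pm\bigl(\int_\gamma\alpha_a\bigr)dw_a$, and it is closed. Hence $\alpha_a$, viewed as a $V$-valued function, depends only on $w_a$. Let $W_a\subset V$ be the span of its values. Since $\langle\alpha_a,\alpha_c\rangle=0$ identically, $W_a\perp W_c$ for $a\neq c$. The section $\alpha_a$ is single-valued on a finite covering of a Zariski open subset of $U$, so $W_a$ is $\fg$-invariant.
\par
Each $W_a$ therefore either contains a given block $V_i$ or is orthogonal to it, and at most one $W_a$ contains it. The $\alpha_a$ span $H^{1,0}$, so $V_i\cap H^{1,0}$ is a line.
\end{proof}

\section{Lagrangian fibrations of hyperk\"ahler manifolds}

From now on $X$ is a {\em projective hyperk\"ahler manifold} of dimension $2n$. This means that $X$ is projective and simply connected, and that $H^0(X,\Omega^2)$ is spanned by a symplectic form $\sigma$. A {\em Lagrangian fibration} is a surjective morphism $\pi:X\to B$ with connected fibres onto a normal projective variety with $0<\dim B<2n$. By Matsushita's theorems \cite{Mat1,Mat2}, $\dim B=n$ and all components of all fibres are Lagrangian. Let $U$ be the open subset of $B_{\rm reg}$ over which $\pi$ is smooth. Over $U$ we have an integrable system, and we use the notation of \S\ref{systems}.
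\par
The restriction map $H^2(X)\to H^2(X_b)$ has rank one \cite{Voi,Og}. By the global invariant cycle theorem \cite{Del},
\begin{equation}\dim\,(\Lambda^2V)^\Gamma=1.\label{one}\end{equation}

\subsection{Local monodromy}

A {\em local monodromy} is the monodromy $T\in\Gamma$ around a general point of a prime divisor $D\subset B\setminus U$. These elements generate $\Gamma$. Indeed, since $\pi$ is equidimensional, the preimage of $B_{\rm reg}$ has a complement of codimension at least $2$ in $X$, and so it is simply connected. The fibres being connected, $B_{\rm reg}$ is simply connected as well.
\par
The following lemma reflects the description of general singular fibres by Hwang and Oguiso \cite{HO}. We give a direct proof.

\begin{lemma} Every local monodromy satisfies $\rank(T-1)\leq 2$.\label{rank}
\end{lemma}
\begin{proof} Let $b\in D$ be general, and let $t,s_1,\dots,s_{n-1}$ be coordinates on a small polydisc $\Delta$ around $b$, with $D=\{t=0\}$. Let $F$ be the reduced fibre over $b$. Stratify $\pi^{-1}(D)$ by smooth subvarieties. By generic smoothness, each stratum maps submersively to $D$ at its points over $b$. Hence the Hamiltonian vector fields of the functions $\pi^\ast s_j$ are linearly independent at every point of $F$. They commute and preserve the fibres, so they define a homomorphism $\oC^{n-1}\to\Aut^0(F)$. The Zariski closure $P$ of its image is a connected commutative algebraic group. A closed $P$-orbit $A\subset F$ is then an abelian variety of dimension at least $n-1$.
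\par
We use rational homology. The map $H_1(A)\to H_1(F)$ is injective. Indeed, an ample class $\ell$ on $F$ defines a nondegenerate form on $H_1(A)$, and $H_1(P)\to H_1(A)$ is surjective. Thus for $0\neq c\in H_1(A)$ there is a loop $\gamma$ in $P$ such that $\ell$ is nonzero on the $2$-cycle $\gamma\cdot c$ swept out by the action. The class of this cycle depends only on the image of $c$ in $H_1(F)$.
\par
For small $\Delta$ the space $H_1(F)$ injects into $H_1(\pi^{-1}\Delta)$, which therefore has dimension at least $2n-2$. Now $H_1(\pi^{-1}(\Delta\setminus D))$ surjects onto $H_1(\pi^{-1}\Delta)$. It is spanned by the homology of a smooth fibre and by a meridian of a component of $\pi^{-1}(D)$, and the meridian dies in $\pi^{-1}\Delta$. Hence the $T$-coinvariants of the first homology of a smooth fibre have dimension at least $2n-2$.
\end{proof}

\subsection{Global monodromy}

\begin{proposition} Exactly one of the following holds:
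\begin{itemize}
\item[(i)] $\pi$ is isotrivial;
\item[(ii)] $\Gamma$ is Zariski dense in $\Sp(V)$;
\item[(iii)] $n\geq 2$, and $V$ is the sum of $n$ blocks of dimension $2$, on which $\Gamma$ acts through the full symmetric group $\Sigma_n$.
\end{itemize}
In case (iii) a local monodromy either preserves every block, or is an involution which exchanges two blocks and is the identity on the others.\label{three}
\end{proposition}
\begin{proof} The space $V_0$, if nonzero, and each $\Gamma$-orbit of blocks contribute independent invariant elements of $\Lambda^2V$. By \eqref{one}, either $V=V_0$, which is (i), or $V_0=0$ and $\Gamma$ is transitive on the blocks. If $m=1$, we have (ii).
\par
Suppose that $m>1$. Then some local monodromy $T$ moves a block, say $TV_1=V_2$. The map $T-1$ is injective on $V_1$, so Lemma \ref{rank} gives $\dim V_1=2$, $m=n$, and $(T-1)V=(T-1)V_1\subset V_1\oplus V_2$. As $T$ permutes the blocks, it is the identity on $V_j$ for $j\geq 3$, and $TV_2=V_1$. For $x\in V_1$ write $(T-1)Tx=(T-1)x'$ with $x'\in V_1$. Comparing components gives $x'=-x$ and $T^2x=x$. Thus $T$ is as stated. Finally, a transitive group generated by transpositions is $\Sigma_n$.
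\end{proof}

\subsection{Exchanging divisors}

In case (iii) we call a prime divisor $D\subset B$ {\em exchanging} if its local monodromy exchanges two blocks. For $X=Y^{[n]}$ this is the discriminant in $S^n\oP^1$. Its preimage consists of the Hilbert--Chow divisor and of a component of multiplicity $2$. The latter is present in general.

\begin{proposition} If $D$ is exchanging, then $\pi^\ast D$ has a component of multiplicity $2$.\label{even}
\end{proposition}
\begin{proof} Choose algebraic local coordinates $t$ and $s=(s_1,\dots,s_{n-1})$ at a general point of $D=\{t=0\}$, and pass to the double covering $t=z^2$. Since $T^2=1$, the period map extends holomorphically across $z=0$, and so does the bundle $H^{1,0}$ together with its Hodge metric. At $z=0$ the covering involution acts by $T$, which is real and has a $2$-dimensional $(-1)$-eigenspace. Its determinant on $H^{1,0}$ is therefore $-1$. Consequently $\Lambda^nH^{1,0}$ has a nowhere vanishing local section $\Theta$ which is odd under the involution. Viewing $\Theta$ as a holomorphic volume form on the fibres, we can write
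\begin{equation}\sigma^n=h(z,s)\,dz\wedge ds_1\wedge\dots\wedge ds_{n-1}\wedge\Theta,\label{volume}\end{equation}
where $h$ is holomorphic for $z\neq 0$ and even in $z$.
\par
Let $v(\epsilon)$ be the volume, with respect to $\sigma^n\wedge\bar\sigma^n$, of the part of $X$ over $\{|t|<\epsilon,\ |s|<\delta\}$, for a fixed small $\delta$. It is comparable to the integral of $|h|^2$ over $\{|z|^2<\epsilon,\ |s|<\delta\}$. This integral is finite, so $h$ extends holomorphically across $z=0$. At a general point of $D$ it is $z^{2k}$ times a unit, for some $k\geq 0$, and $v(\epsilon)$ is comparable to $\epsilon^{2k+1}$. On the other hand, near a general point of a component of multiplicity $\mu$ the function $t$ is the $\mu$-th power of a coordinate, and so $v(\epsilon)\geq c\,\epsilon^{2/\mu}$ with $c>0$. Thus $2k+1\leq 2/\mu$. We conclude that $h$ is a unit and that all multiplicities are $1$ or $2$.
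\par
Suppose that some component has multiplicity $1$. Then $\pi$ has a section over an \'etale neighbourhood of a general point of $D$, and the smooth fibres form an abelian scheme there. After the base change $t=z^2$ its monodromy around $z=0$ is trivial. By the criterion of N\'eron--Ogg--Shafarevich \cite{ST}, it extends to an abelian scheme $\sA$ across the generic point of $\{z=0\}$. We obtain a rational map $\psi:\sA\dashrightarrow X$ over $B$, and $\psi^\ast\sigma^n$ is nowhere zero by \eqref{volume}. At a general point of the divisor $\{z=0\}\subset\sA$ the map $\psi$ is defined, because $X$ is projective, and hence it is \'etale. It maps this divisor onto a component of $\pi^{-1}(D)$ along which $t=z^2$ vanishes to order $2$.
\end{proof}

\section{Transverse Hilbert schemes of K3 surfaces}

\subsection{A splitting theorem}

Elliptic fibrations are not required to have sections. A finite surjective morphism of normal varieties is {\em quasi-\'etale} if it is \'etale in codimension one, and a {\em reflexive} form is a holomorphic form on the smooth locus.

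\begin{definition} Let $f_i:Y_i\to\oP^1$, $i=1,\dots,n$, be projective elliptic K3 surfaces with symplectic forms $\sigma_i$. Let $\sG$ be a finite group of automorphisms of $\prod Y_i$ which preserves $\sum\sigma_i$ and permutes the fibres of $\prod f_i$. We call $\bigl(\prod Y_i\bigr)/\sG\to(\oP^1)^n/\sG$ a {\em fibred quotient}. Two fibrations are {\em birational} if there is a birational map of the total spaces which takes general fibres to general fibres.
\end{definition}

We shall use the following three results.
\begin{itemize}
\item[1.] (Birkar \cite[Theorem 1.8]{Bir}.) Let $E$ be an effective divisor on $X$ which does not dominate $B$. Suppose that every prime divisor of $B$ is the image of a prime divisor of $X$ not contained in $E$. Then, for small $\epsilon>0$, the $(K_X+\epsilon E)$-minimal model program over $B$ with scaling terminates and contracts all components of $E$.
\item[2.] (The decomposition theorem \cite{Dru,GGK,HP}.) A projective variety with canonical singularities and trivial canonical class has a quasi-\'etale covering $A\times Y_1\times\dots\times Y_r$. Here $A$ is an abelian variety, and each $Y_j$ has dimension at least $2$, canonical singularities and trivial canonical class. Every quasi-\'etale covering of $Y_j$ has no nonzero reflexive $1$-forms, and at most one reflexive $2$-form up to scale.
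\item[3.] (Campana \cite{Cam}.) If such a factor $Y_j$ is a surface, then its smooth locus has finite fundamental group.
\end{itemize}

\begin{proposition} In case (iii) of Proposition \ref{three}, $\pi$ is birational to a fibred quotient.\label{split}
\end{proposition}
\begin{proof} Let $\tilde U\to U$ be the $\Sigma_n$-covering on which the blocks are single-valued, and put $\tilde X=X\times_B\tilde U$.

\smallskip
{\em Step 1: a smooth projective model of $\tilde X$ carries $n$ linearly independent holomorphic $2$-forms which vanish on the fibres.}
The variety $\tilde X$ is a torsor under an abelian scheme $\sA\to\tilde U$. The flat endomorphisms of $V$ over $\tilde U$ are spanned by the $n$ projections onto the blocks, and so have type $(0,0)$. By the equivalence between abelian schemes and polarisable variations of weight one \cite[\S4.4]{Del}, there are endomorphisms $e_1,\dots,e_n$ of $\sA$ inducing a basis of this space. Every block meets $H^{1,0}$, so the $e_j^\ast$ are linearly independent on $H^{1,0}$.
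\par
For this step we may shrink $U$ so that $\tilde X\to\tilde U$ has an \'etale multisection, of degree $d$ say. Define $\nu:\tilde X\to\sA$ by $\nu(x)=\sum(x-y)$, where $y$ runs over the points of the multisection in the fibre of $x$. On each fibre $\nu$ is a translate of multiplication by $d$. Put
$$\tau_j=\nu^\ast e_j^\ast\,\nu_\ast\sigma,$$
where $\nu_\ast$ is the trace. Traces under generically finite rational maps, and pullbacks under rational maps, preserve holomorphic forms on smooth projective varieties. Thus the $\tau_j$ are holomorphic on any smooth projective model of $\tilde X$, and they vanish on the fibres. The form $\nu^\ast\nu_\ast\sigma$ is the sum of the translates of $\sigma$ by the $d$-torsion points, and translations do not change $\theta$. Hence $\theta_{\tau_j}=d^{2n}e_j^\ast\circ\theta$, and the $\tau_j$ are linearly independent.

\smallskip
{\em Step 2: the branch divisor can be contracted.}
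Let $E$ be the sum of those components of the divisors $\pi^\ast D$, with $D$ exchanging, which have odd multiplicity. Since $\pi$ is equidimensional, every prime divisor of $X$ outside $\pi^{-1}(U)$ dominates a divisor $D\subset B$. If its multiplicity is $\mu$, then its meridian acts on $V$ by $T^\mu$. Hence $E$ is the branch divisor of $\tilde X$ over $X$.
\par
By Proposition \ref{even}, Birkar's theorem applies to $E$. It gives a birational map $X\dashrightarrow X'$ over $B$ which contracts $E$, extracts no divisors, and is an isomorphism over $U$. The variety $X'$ is klt with trivial canonical class, so its singularities are canonical. The normalisation of $X'$ in the function field of $\tilde X$ is quasi-\'etale over $X'$. Applying the decomposition theorem to it, we obtain a quasi-\'etale covering
$$Z=A\times Y_1\times\dots\times Y_r\longrightarrow X',$$
on which the $\tau_j$ are linearly independent reflexive $2$-forms.

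\smallskip
{\em Step 3: $Z$ is a product of surfaces.}
By purity of the branch locus, $Z\to X'$ is \'etale over $\pi^{-1}(U)$. A connected component $F$ of a fibre of $Z$ over $U$ is thus an abelian variety with $H^1(F,\oC)=V$, contained in $Z_{\rm reg}$ and Lagrangian for $\sigma$. A holomorphic $1$-form on $A$ restricts to a class in $V$ fixed by a subgroup of finite index in $\Gamma$. As $V_0=0$, this class is zero. Hence $F$ lies in a fibre of $Z\to A$. The $Y_j$ have no $1$-forms, so $\sigma$ is the sum of a form on $A$ and a generically nondegenerate form on $\prod Y_j$. Therefore $n=\dim F\leq n-\frac12\dim A$, and $A$ is a point.
\par
The space of reflexive $2$-forms on $Z$ now has dimension at most $r$, and $r\leq n$. By Step 1, $r=n$, every $Y_i$ is a surface, and the $\tau_j$ span this space. The minimal resolution of $Y_i$ is a K3 surface. Using Campana's result, we replace $Y_i$ by a quasi-\'etale covering with simply connected smooth locus. Then $Z\to X'$ restricts to the universal covering of $X'_{\rm reg}$, so $X'=Z/\sG$ for a finite group $\sG$.

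\smallskip
{\em Step 4: the fibration.}
Write $\sigma=\sum\sigma_i$ with $\sigma_i$ a symplectic form on $Y_i$. Each $\sigma_i$ is a combination of the $\tau_j$ and so vanishes on $F$. The projection of $F$ to $Y_i$ therefore has dimension at most one, and $F=C_1\times\dots\times C_n$ for smooth curves $C_i\subset (Y_i)_{\rm reg}$ of genus one. On the minimal resolution of $Y_i$ the curve $C_i$ is a fibre of an elliptic fibration $f_i$. The varieties $F$ form a connected family, so all of them are fibres of $\prod f_i$. They are permuted by $\sG$.
\par
The only $2$-forms on $Z$ with square zero are the multiples of the $\sigma_i$. Hence $\sG$ permutes the $\sigma_i$ and their kernel foliations. In other words, every element of $\sG$ is a permutation of the factors composed with isomorphisms between them. The action of $\sG$ thus lifts to the product of the minimal resolutions, and we obtain the required fibred quotient.
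\end{proof}

\subsection{Quotients of products of K3 surfaces}

Quotients of this kind go back to Fujiki \cite{Fuj} and have been studied by Menet \cite{Men}. We need to know when they have a smooth hyperk\"ahler model. Call an element of $\sG$ a {\em reflection} if its fixed locus has a component of codimension $2$. The next lemma is a global version of a theorem of Verbitsky \cite{Ver}.

\begin{lemma} Suppose that a fibred quotient $Q=\bigl(\prod Y_i\bigr)/\sG$ is birational to $X$. Then $\sG$ is generated by reflections, and every point of $\prod Y_i$ with nontrivial stabiliser is fixed by a reflection.\label{reflections}
\end{lemma}
\begin{proof} The variety $Q$ is $\oQ$-factorial, with canonical singularities and trivial canonical class. Let $X_1\to Q$ be a crepant $\oQ$-factorial terminalisation \cite{BCHM}. A minimal model birational to a projective hyperk\"ahler manifold is again a hyperk\"ahler manifold \cite{Nam,GLR}. Thus $X_1$ is smooth and simply connected, and $X_1\to Q$ is a symplectic resolution. Such resolutions are semismall \cite{Kal}, so every exceptional divisor maps onto a subvariety of codimension $2$, contained in the singular locus of $Q$.
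\par
Suppose that no reflection fixes a point $y$. Fixed loci have even codimension, so $Q$ is smooth in codimension $2$ near the image of $y$, and no exceptional divisor lies over this point. Since $Q$ is $\oQ$-factorial, $X_1\to Q$ is an isomorphism there. Hence $Q$ is smooth at the image of $y$, and the stabiliser of $y$ is trivial by purity of the branch locus.
\par
Let $\sG_0$ be the normal subgroup generated by reflections. An inertia subgroup in $\sG$ of a prime divisor of $X_1$ fixes pointwise a subvariety of $\prod Y_i$ of codimension at most $2$, and so it lies in $\sG_0$. The normalisation of $X_1$ in the function field of $\bigl(\prod Y_i\bigr)/\sG_0$ is therefore \'etale over $X_1$, and $\sG_0=\sG$.
\end{proof}

We recall that a nontrivial symplectic automorphism of finite order of a K3 surface has finitely many fixed points, and at least two of them \cite{Nik}.

\begin{proposition} Let $n\geq 2$ and suppose that $\pi$ is birational to a fibred quotient. Then $\pi$ is birational to a fibred quotient $Y^n/\sG$ in which all factors are the same elliptic K3 surface $f:Y\to\oP^1$ and $\sG$ contains the permutation group $\Sigma_n$. If $n\geq 3$, we can take $\sG=\Sigma_n$.\label{group}
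\end{proposition}
\begin{proof} As in Step 4 above, $\sG$ permutes the factors. Let $N_i$ be the subgroup acting only on $Y_i$. Then $\prod N_i$ is normal in $\sG$. An element of $N_i$ which acts trivially on the base of $f_i$ is symplectic, and so translates the general fibre. Hence the minimal resolution of $Y_i/N_i$ is again an elliptic K3 surface. Replacing $Y_i$ by this surface and $\sG$ by $\sG/\prod N_i$, we may assume that all $N_i$ are trivial.
\par
Consider the fixed locus of an element of $\sG$. A cycle of factors of length $l$ contributes at least $2(l-1)$ to its codimension, and an invariant factor with nontrivial action contributes $2$. A reflection therefore has the form
\begin{equation}(y_i,y_j)\mapsto(g^{-1}y_j,\,gy_i)\label{swap}\end{equation}
for an isomorphism $g:Y_i\to Y_j$, and is the identity on the other factors. Since $h^{2,0}(X)=1$, the group $\sG$ is transitive on the factors. By Lemma \ref{reflections}, it acts on them through $\Sigma_n$, and every transposition is induced by a reflection. We use one reflection for each transposition $(1j)$ to identify $Y_j$ with $Y=Y_1$. These identifications respect the symplectic forms and the elliptic fibrations, and the chosen reflections generate the standard copy of $\Sigma_n$.
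\par
Now let $n\geq 3$, and let $G$ be the set of $g\in\Aut(Y)$ with $(g,g^{-1},1,\dots,1)\in\sG$. The reflections in $\sG$ are exactly the maps \eqref{swap} with $g\in G$. For $g,g'\in G$ the commutator of $(g,g^{-1},1,\dots,1)$ and $(g',1,g'^{-1},1,\dots,1)$ lies in $N_1$, and so is trivial. It follows that $G$ is an abelian group, and that $\sG$ contains every $(g_1,\dots,g_n)\in G^n$ with $g_1\cdots g_n=1$. By Lemma \ref{reflections}, a point of $Y^n$ with nontrivial stabiliser has two coordinates in the same $G$-orbit. It suffices to show that $G$ is trivial.
\par
Suppose that $1\neq g_1\in G$, and let $x_1$ be a fixed point of $g_1$. If $x$ is another one and $y_3,\dots,y_n$ are general, then $(x_1,x,y_3,\dots,y_n)$ is fixed by $(g_1,g_1^{-1},1,\dots,1)$. Hence all fixed points of $g_1$ lie in $Gx_1$. There are at least two of them, so some $g_2\in G$ moves $x_1$. Put $g_3=(g_1g_2)^{-1}$, and choose points $x_2,x_3$ fixed by $g_2,g_3$ respectively. For general $y_4,\dots,y_n$ the point $(x_1,x_2,x_3,y_4,\dots,y_n)$ is fixed by $(g_1,g_2,g_3,1,\dots,1)$, so two of $x_1,x_2,x_3$ lie in the same $G$-orbit. Points in one orbit of an abelian group have the same stabiliser. Thus some $x_j$ is fixed by two of $g_1,g_2,g_3$, and hence by all three. Being fixed by $g_1$, it lies in $Gx_1$. Then $g_2$ fixes $x_1$, a contradiction.
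\end{proof}

\subsection{The characterisation}

We can now state and prove the main result.

\begin{theorem} Let $\pi:X\to B$ be a non-isotrivial Lagrangian fibration of a projective hyperk\"ahler manifold of dimension $2n\geq 4$. The following are equivalent:
\begin{itemize}
\item[(i)] the monodromy group of $\pi$ is not Zariski dense in $\Sp(2n)$;
\item[(ii)] the endomorphism ring of a very general fibre is larger than $\oZ$;
\item[(iii)] $\pi$ is bi-Hamiltonian;
\item[(iv)] $\pi$ is birational to a fibred quotient $Y^n/\sG$, where $f:Y\to\oP^1$ is an elliptic K3 surface and $\Sigma_n\subset\sG$.
\end{itemize}
If $n\geq 3$, they are also equivalent to:
\begin{itemize}
\item[(v)] $\pi$ is birational to the transverse Hilbert scheme $f^{[n]}:Y^{[n]}_f\to S^n\oP^1$ of a projective elliptic K3 surface $f:Y\to\oP^1$.
\end{itemize}\label{main}
\end{theorem}
\begin{proof} By Propositions \ref{three}, \ref{split} and \ref{group}, (i) implies (iv), and for $n\geq 3$ it implies (v). Condition (v) is the case $\sG=\Sigma_n$ of (iv).
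\par
If (iv) holds, then the general fibre is isogenous to a product of elliptic curves, which gives (ii). An endomorphism of a very general fibre commutes with a subgroup of finite index in $\Gamma$, so (ii) implies (i).
\par
Assume (iv) again. The stabiliser in $\sG$ of the first factor induces a finite group of automorphisms of $\oP^1$. Let $w$ be a nonconstant rational function invariant under this group. The rational bivector
$$\Pi=\sum_{i=1}^n w\bigl(f(y_i)\bigr)\,\sigma_i^{-1}$$
on $Y^n$ is $\sG$-invariant, Poisson, and compatible with $\sum\sigma_i^{-1}$. The roots of its Pfaffian polynomial are the functions $w(f(y_i))$. This proves (iii). Finally, (iii) implies (i) by Proposition \ref{biham}.
\end{proof}

Birational hyperk\"ahler manifolds are deformation equivalent \cite{Huy}, so we obtain:

\begin{corollary} Let $X$ be a projective hyperk\"ahler manifold of dimension $2n\geq 6$ which is not deformation equivalent to the Hilbert scheme of a K3 surface. Then every non-isotrivial Lagrangian fibration of $X$ has Zariski dense monodromy in $\Sp(2n)$. In particular, its very general fibre is a simple abelian variety with Picard number one.\hfill$\Box$
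\end{corollary}

\begin{example} For $n=2$, condition (iv) does not imply (v). Take three smooth conics in a pencil with four distinct base points. The double plane branched along them has rational double points, and its minimal resolution is a K3 surface. The lines pull back to a linear system $|H|$ of curves of genus $2$. For a general polarisation, the moduli space of stable sheaves with Mukai vector $(0,H,1)$ is a projective hyperk\"ahler fourfold, fibred over $|H|$ by the Jacobians of these curves \cite{Muk,Yos}. General tangent lines to the conics give irreducible nodal curves, so the fibration is not isotrivial.
\par
By Desargues' theorem the pencil cuts out an involution on a general line. The corresponding curve thus has an equation $y^2=\prod_{i=1}^3(x^2-c_i)$, and its Jacobian is not simple. Hence (ii) holds. However, with the invariant polarisation of \eqref{one}, the general fibre of $f^{[2]}$ is a polarised product, and the Jacobian of a smooth curve is not.
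\end{example}

\begin{remark} Isotrivial fibrations have to be excluded from Theorem \ref{main}. The generalised Kummer varieties of a product of two elliptic curves are fibred by powers of one of these curves, and they are not birational to Hilbert schemes of K3 surfaces.
\end{remark}

\end{document}
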